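# Logarithmic dimension bounds for Rips complexes, and an exponential lower bound for triangulating the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if every vertex of a finite simplicial complex has fewer than Δ neighbours, then the topology that survives in its Rips complexes at large scales has dimension O(log Δ). Consequently, every triangulation of a closed aspherical d-manifold has exp(Ω(d)) vertices. The best previous bound was exp(Ω(√d)), and for the torus the new bound is optimal up to the base. We also study the size of simplicial c-approximations, in all homological degrees, of the Rips filtration of an arbitrary finite metric space. Exponential size is known to be necessary for c < √2. For every constant c > √2 we show that quasi-polynomial size suffices and polynomial size does not.

## 1. Introduction

Dey, Fan and Wang [DFW] studied the graph induced complex in order to combine the topological power of the Rips complex with the small size of a witness complex. Two general questions lie behind this aim. How small can a complex be if it captures the persistent topology of a point set in all degrees? How many points are needed to carry persistent topology of a given dimension?

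**Conventions.** Logarithms are natural. For a metric space P, the Rips complex $VR_t(P)$ consists of the finite subsets of diameter at most t.

For a simplicial complex X, let Δ(X) be one plus the maximum degree of its 1-skeleton. Let $X^{[c]}$ be the Rips complex at scale c of the vertices of X with the graph distance.

A map **has dimension at most k** if, up to homotopy, it factors through a finite CW complex of dimension at most k. Such a map vanishes on homology in degrees above k, with any coefficients.

Following [M], a **c-approximation** of VR(P) is a diagram $(F_t)_{t\ge0}$ of finite simplicial complexes and simplicial maps that is multiplicatively c-interleaved with VR(P), after both are replaced by weakly equivalent diagrams. In particular, $H_*(VR_t)\to H_*(VR_{c^2t})$ factors through $H_*(F_{ct})$.

### Previous results

*Triangulations.* Kühnel and Lassmann [KL] triangulated the torus $T^d$ with $2^{d+1}-1$ vertices in 1988. The lower bound remained quadratic [AM] until 2026, when Frick, Hosseini, Myzelev, Narnapatti and Vasileuski [F+] proved the bound exp(Ω(√d)) for tori and all closed aspherical d-manifolds. They showed that any map from an n-vertex complex to an aspherical complex has dimension O(log² n). That theorem is sharp, because $\mathbb{RP}^d$ has triangulations with exp(O(√d)) vertices [F+], improving [AAK]. A better bound for the torus must therefore distinguish it from projective space.

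*Approximations.* Sheehy [S] gave linear-size approximations in bounded doubling dimension. For arbitrary n-point metrics, Choudhary, Kerber and Raghvendra [CKR] obtained polynomial size with a polylogarithmic approximation factor. McCabe [M] proved that size $2^{n/3}$ can be necessary when c < √2. For constant c ≥ √2, his lower bounds are superlinear but polynomial. I know of no previous subexponential upper bound in that range that covers all degrees.

### New results

**Theorem 1.** Let X be a finite simplicial complex, let h = 2 log Δ(X) + 1, and let ℓ ≥ 1 be an integer. The inclusion $X\to X^{[2^{\ell+1}-2]}$ has dimension at most
$$1+6h\max\{2,(4h)^{1/\ell}\}.$$
In particular, taking ℓ = ⌈log₂ 4h⌉, the inclusion $X\to X^{[16h]}$ has dimension at most **24 log Δ(X) + 13**.

The case ℓ = 1 has the exponent 2 of [F+]. The new features are that the exponent falls to 1 and that the bound depends only on the degree, so it can be applied in a universal cover.

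**Theorem 2.**

(a) If X is a finite connected aspherical simplicial complex, then the cohomological dimension of π₁X is at most 24 log Δ(X) + 14. Hence every finite simplicial complex homotopy equivalent to a closed aspherical d-manifold has at least $e^{(d-14)/24}$ vertices in a single vertex star. In particular, **the minimum number of vertices in a triangulation of $T^d$ is $2^{\Theta(d)}$.**

(b) In every open cover of $\mathbb R^d$ by sets of uniformly bounded diameter, some member meets at least $e^{(d-14)/24}$ members, counting itself.

**Theorem 3.**

(a) Let P be a metric space with n ≥ 2 points and doubling dimension ddim. Let t > 0 and $c=2^{\ell+1}-2$. Then, with absolute implied constants:

- $VR_t(P)\to VR_{ct}(P)$ has dimension $O((\log n)^{1+1/\ell})$;
- $VR_t(P)\to VR_{3ct}(P)$ has dimension $O((1+\mathrm{ddim})^{1+1/\ell})$.

(b) For every integer r ≥ 1 and all large n, there is an n-point metric space for which $H_j(VR_1;\mathbb F_2)\to H_j(VR_r;\mathbb F_2)$ is nonzero for some $j\ge(\log n)^{1+1/(3r)}$.

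Thus the exponent tends to 1 as the ratio of scales grows, but it is not 1 for any fixed ratio.

**Theorem 4.**

(a) For 0 < ε ≤ 1/2 and every n-point metric space P, the filtration VR(P) has a $\sqrt{2e^{\varepsilon}}$-approximation that is a filtration with vertices in P and $n^{O(\varepsilon^{-2}\log^3 n)}$ simplices in total.

(b) For every c ≥ 1 and all large n, there is an n-point metric space P such that every c-approximation of VR(P) has a stage with at least $2^{(\log n)^{1+1/(3\lceil c^2\rceil)}}$ simplices.

With McCabe's bound, this shows that √2 is the exact threshold between exponential and quasi-polynomial size. It also shows that no constant factor admits polynomial size.

### Method and credit

The idea of bounding Morse indices by an entropy term and a trace estimate appears in [F+], where it is applied to probability measures on vertices. We work instead with measures on *pairs* of vertices, that is, with reversible random walks. We impose two constraints that support each other:

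- An information inequality bounds the entropy, and is convex wherever the walk has a large spectral gap.
- A second constraint converts bounded entropy into a large spectral gap, and is convex outside a subspace of small dimension.

The link between maximal correlation and information inequalities goes back to Ahlswede and Gács [AG]. The localization schemes of Chen and Eldan [CE] suggested the choice of constraints.

Theorem 3(b) iterates a block construction in the spirit of [AAK]. Theorem 4(a) combines weighted witness complexes [BGO], averaged distances [AMMW], sparse sampling [A] and exponential shifts [MPX]. Related covers of polylogarithmic multiplicity occur in learning theory [Z].

## 2. Proof of Theorem 1

Let V be the vertex set of X, with graph distance dist. Write n = |V| and Δ = Δ(X). We may assume n ≥ 2. Let H denote Shannon entropy and I mutual information. Put
$$\theta=\min\{\tfrac12,(4h)^{-1/\ell}\},\qquad q=2h/\theta,\qquad r=2^\ell-1,\qquad \delta=\tfrac1{32}.$$
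We must show that $X\to X^{[2r]}$ has dimension at most 3q + 1.

Choose 0 < ε ≤ 1/(10r) so small that
$$-\varepsilon\log\varepsilon-(1-\varepsilon)\log(1-\varepsilon)+\varepsilon\log n\le\delta. \tag{1}$$

### 2.1 A space of random walks

Let $\mathcal C$ be the set of symmetric probability distributions on V × V with full support. It is an open convex subset of an affine space. For $\gamma\in\mathcal C$, let (U,U′) have law γ, and let x be the common law of U and U′.

Regard a point p ∈ |X| as a probability distribution on V. Define
$$x_p=(1-\tfrac\varepsilon3)\,p+\tfrac\varepsilon3\cdot\mathrm{uniform},\qquad \iota(p)=x_p\otimes x_p\in\mathcal C .$$
Put $\kappa=\frac12(\varepsilon/3n)^2$. Let $\mathcal C_\kappa\subset\mathcal C$ be the compact set where all entries are at least κ.

For a nonconstant function f: V → ℝ, put
$$R_f(\gamma)=\frac{\operatorname{Cov}(f(U),f(U'))}{\operatorname{Var}f(U)},\qquad \lambda(\gamma)=\sup_f|R_f(\gamma)|.$$
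For a stochastic V × V matrix Q, let Y and Y′ be obtained by applying Q independently to U and U′. Put
$$G_Q(\gamma)=I(Y;Y')-\theta\, I(U;Y).$$

The functions $R_f$ and $G_Q$ are smooth on $\mathcal C$. For $G_Q$ this holds because each probability involved is linear in γ and is either identically zero or everywhere positive.

We may normalize f by Σf = 0 and Σf² = 1. Then f and Q range over compact sets. By uniform continuity there are nonempty finite families $\mathcal F$ and $\mathcal Q$ such that, on $\mathcal C_\kappa$,
$$q\lambda\le \max_{f\in\mathcal F}q|R_f|+\tfrac14,\qquad \sup_Q G_Q\le\max_{Q\in\mathcal Q}G_Q+\tfrac\delta2. \tag{2}$$

The *constraints* are the following finitely many smooth functions on $\mathcal C$:

- **(A)** κ − γ(u,v) for u,v ∈ V, and Pr[dist(U,U′) > 1] − ε;
- **(B)** $G_Q-\delta/2$ for $Q\in\mathcal Q$;
- **(C)** $\pm qR_f-H(U)-\frac14$ for $f\in\mathcal F$ and both signs.

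Let K be the set where all constraints are nonpositive. It is a compact subset of $\mathcal C_\kappa$.

All constraints are strictly negative on ι(|X|). Indeed, U and U′ are independent there, so $R_f=0$ and I(Y;Y′) = 0. Moreover, both lie in the simplex supp p with probability at least 1 − 2ε/3.

### 2.2 Consequences of the constraints

**Lemma 5.** Every γ ∈ K satisfies λ(γ) ≤ θ/2 and $(x\otimes x)\{\mathrm{dist}\le r\}>\frac12$.

*Proof.* By (B) and (2), every stochastic matrix Q satisfies
$$I(Y;Y')\le\theta\, I(U;Y)+\delta. \tag{3}$$
Taking Q to be the identity gives I(U;U′) ≤ θH(U) + δ. Conditioning on whether dist(U,U′) > 1, and using (A) and (1), gives H(U′|U) ≤ log Δ + δ. Adding these inequalities yields (1 − θ)H(U) ≤ log Δ + 2δ. Therefore
$$H(U)\le2\log\Delta+4\delta\le h-\tfrac12 .$$
By (C) and (2), qλ ≤ H(U) + 1/2 ≤ h. This proves λ ≤ θ/2.

Let $U_0,U_1,\dots$ be the stationary Markov chain with transition matrix T(u,v) = γ(u,v)/x(u). It is reversible because γ is symmetric. Put $a_j=I(U_0;U_j)$.

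The pair $(U_j,U_{j+1})$ has law γ. By reversibility and the Markov property, $U_0$ and $U_{2j+1}$ are obtained from its two entries by independent applications of $T^j$. So (3) with $Q=T^j$ gives
$$a_{2j+1}\le\theta a_j+\delta .$$
Since $a_0=H(U)\le h$, applying this ℓ times gives $a_r\le\theta^\ell h+2\delta\le 5/16$.

By Pinsker's inequality, the law of $(U_0,U_r)$ is within total variation distance $\sqrt{5/32}<0.4$ of x ⊗ x. Also $\Pr[\mathrm{dist}(U_0,U_r)>r]\le r\varepsilon\le0.1$. The second claim follows. ∎

### 2.3 Second derivatives

Fix γ ∈ K and a tangent direction $\dot\gamma$. Dots denote derivatives at t = 0 along the line $\gamma+t\dot\gamma$. If a distribution p depends affinely on γ, then its entropy has second derivative $-\sum\dot p^2/p$, summed over its support.

**Lemma 6.** For every Q, we have $\ddot G_Q\ge0$.

*Proof.* We have
$$G_Q=(2-\theta)H(Y)-H(Y,Y')+\theta H(Y|U),$$
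and the last term is affine in γ. Let p(y,y′) be the law of (Y,Y′), with marginal p(y). Put
$$s(y,y')=\dot p(y,y')/p(y,y'),\qquad a(y)=\dot p(y)/p(y),$$
with value zero off the supports. Writing ‖·‖ for the L² norm under these laws,
$$\ddot G_Q=\|s\|^2-(2-\theta)\|a\|^2 .$$

We have $\mathbb E[s|Y]=a(Y)$, $\mathbb E[s|Y']=a(Y')$ and $\mathbb E\,a(Y)=0$. The function f = Qa has mean zero under x, and $\mathbb E f(U)^2\le\|a\|^2$ by Jensen's inequality. Hence
$$\mathbb E[a(Y)a(Y')]=\mathbb E[f(U)f(U')]\le\lambda\|a\|^2.$$
By Cauchy–Schwarz,
$$2\|a\|^2=\mathbb E\big[s\cdot(a(Y)+a(Y'))\big]\le\|s\|\sqrt{2(1+\lambda)}\,\|a\|.$$
Thus $\|s\|^2\ge\frac{2}{1+\lambda}\|a\|^2\ge(2-2\lambda)\|a\|^2$. Lemma 5 gives 2λ ≤ θ, which finishes the proof. ∎

On the space of marginal directions $\{\dot x:\sum_u\dot x(u)=0\}$, use the Euclidean norm
$$|\dot x|^2=\sum_u\dot x(u)^2/x(u).$$
For $f\in\mathcal F$, write $\mu=\mathbb Ef(U)$ and D = Var f(U), and define $b_f(\dot x)=\dot\mu^2/D$. This is the square of the inner product of $\dot x$ with the unit vector $x\cdot(f-\mu)/\sqrt D$. So $b_f$ is a positive semidefinite quadratic form of trace 1.

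**Lemma 7.** There is a constant $N_0$, independent of γ ∈ K, with the following property. If F is a constraint of type (C) defined by f, and H(U) has zero derivative in the direction $\dot\gamma$, then
$$\ddot F+N_0\dot F^2\ge\tfrac56\big(|\dot x|^2-3q\,b_f(\dot x)\big).$$

*Proof.* Write $R=R_f$. The variance D and the covariance RD are each an affine function of γ minus μ². So both have second derivative $-2\dot\mu^2$. Differentiating the product RD twice gives
$$\ddot R=-2(1-R)\,b_f-2\dot R\dot D/D .$$
In the given direction $\dot F=\pm q\dot R$. Therefore
$$\ddot F=|\dot x|^2\mp2q(1-R)\,b_f-2\dot F\dot D/D .$$

By Lemma 5, |R| ≤ 1/4, so the middle term is at least $-\frac52q\,b_f$.

The variance D depends only on x and is positive. By compactness there is a constant C such that $|\dot D|/D\le C|\dot x|$ for all γ ∈ K and $f\in\mathcal F$. The last term is therefore at least
$$-2C|\dot F||\dot x|\ge-\tfrac16|\dot x|^2-6C^2\dot F^2.$$
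Take $N_0=6C^2$. ∎

### 2.4 Morse theory

Define $\Phi=\sum_F e^{NF}$, summed over all constraints. Choose $N>N_0$ so large that Φ < 1 on the compact set ι(|X|). The set M = {Φ ≤ 1} is a closed subset of K, so it is compact.

**Lemma 8.** At every point of M, the Hessian of Φ is positive definite on a subspace of codimension at most 3q + 1.

*Proof.* We have
$$\ddot\Phi=N\sum_F e^{NF}\big(\ddot F+N\dot F^2\big).$$
The constraints (A) are affine and include one for each coordinate. Their contribution is therefore strictly positive whenever $\dot\gamma\ne0$. The contribution of (B) is nonnegative by Lemma 6.

Restrict to the directions in which H(U) has zero derivative. This is at most one linear condition. By Lemma 7, the contribution of (C) is then at least a positive multiple of $|\dot x|^2-3q\,b(\dot x)$. Here b is a convex combination of the forms $b_f$, with weights that depend only on the point γ.

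The form b is positive semidefinite of trace 1, so at most 3q of its eigenvalues exceed 1/(3q). Require $\dot x$ to be orthogonal to the corresponding eigenvectors. This adds at most 3q linear conditions on $\dot\gamma$ and makes the contribution of (C) nonnegative. ∎

By Sard's theorem, we can add an arbitrarily small linear function to Φ and obtain a Morse function Ψ. It has the same Hessian as Φ. If the perturbation is small enough, Ψ has a regular value a such that Ψ < a on ι(|X|) and Ψ > a on {Φ = 1}.

Then W = M ∩ {Ψ ≤ a} is a compact sublevel set of Ψ on the open manifold {Φ < 1}. By Lemma 8, its critical points have index at most 3q + 1. By Morse theory [Mi, §3], W is homotopy equivalent to a finite CW complex of dimension at most 3q + 1. Moreover,
$$\iota(|X|)\subseteq W\subseteq K.$$

### 2.5 Returning to the Rips complex

For γ ∈ K with marginal x, put
$$w_u(\gamma)=\max\{0,\;x(B(u,r))-\tfrac12\},$$
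where B(u,r) is the closed ball in the graph distance. By Lemma 5, $\sum_u x(u)\,x(B(u,r))>1/2$, so some $w_u$ is positive.

Two balls of mass greater than 1/2 intersect. So the set $S(\gamma)=\{u:w_u>0\}$ has diameter at most 2r. Normalizing the weights therefore defines a continuous map $\psi:K\to|X^{[2r]}|$.

For p ∈ |X|, the set supp p has diameter at most 1 ≤ r and $x_p$-mass greater than 1/2. Hence supp p ⊆ S(ι(p)), and the segment from p to ψι(p) lies in $|X^{[2r]}|$. The inclusion is thus homotopic to the composite
$$|X|\xrightarrow{\ \iota\ }W\xrightarrow{\ \psi\ }|X^{[2r]}|.$$
This proves Theorem 1. ∎

## 3. Proof of Theorem 2

Given Δ, put k = 24 log Δ + 13 and c = 16(2 log Δ + 1). By Theorem 1, for every finite complex X′ with Δ(X′) ≤ Δ, the inclusion $X'\to X'^{[c]}$ vanishes on homology in degrees above k.

**Part (b).** Suppose every member of the cover has diameter at most b and meets at most Δ members. We may assume d ≥ 2. Let S be a sphere about the origin of radius greater than (c+1)b. Choose finitely many members that cover S and meet S, and let X′ be their nerve. Then Δ(X′) ≤ Δ.

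Send each vertex O of X′ to a point of O ∩ S, and extend linearly over $X'^{[c]}$. The image of each simplex lies within distance (c+1)b of a point of S, so it avoids the origin.

A partition of unity gives a map S → X′. The composite
$$S\to X'\to X'^{[c]}\to\mathbb R^d\setminus\{0\}$$
moves points by at most b, so it is homotopic to the inclusion. It is therefore nonzero on $H_{d-1}$. Hence d − 1 ≤ k. ∎

This already gives the bound for the torus: lift the open vertex stars of a triangulation to $\mathbb R^d$.

**Part (a).** Let G = π₁X, let d be its cohomological dimension, and let Δ = Δ(X). Suppose that d − 1 > k. The universal cover Z of X is contractible and has Δ(Z) = Δ.

Since X is a finite K(G,1), we have
$$H^d_c(Z;\mathbb Z)\cong H^d(G;\mathbb ZG)\ne0$$
by [B, VIII.6.7 and VIII.7.5]. Let φ be a finitely supported d-cocycle representing a nonzero class.

Homomorphisms to ℚ/ℤ separate the elements of any abelian group. So there is a homomorphism $z:C_c^d(Z;\mathbb Z)\to\mathbb Q/\mathbb Z$ that vanishes on the coboundaries of finitely supported cochains but not on φ. Equivalently, z is a possibly infinite d-cycle with coefficients in ℚ/ℤ, and ⟨φ,z⟩ ≠ 0.

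The group G is torsion-free and acts freely on the vertices of Z. It therefore acts freely on the simplices of $Z^{[c]}$, with finitely many orbits. Since Z is contractible, the identity of $C_*(Z)$ extends, one orbit at a time, to an equivariant chain map
$$g:C_*(Z^{[c]})\to C_*(Z).$$
As there are finitely many orbits, there is a constant b such that every g(σ) is supported within distance b of σ.

Let $z_0$ be the finite part of z on the simplices that have a vertex within distance b of supp φ. If a (d−1)-simplex has such a vertex, then all its cofaces are retained, so its coefficient in $\partial z_0$ is zero. Thus $\partial z_0$ is a cycle in a finite subcomplex X′ whose vertices are all farther than b from supp φ.

Since d − 1 > k, we have $\partial z_0=\partial w$ for some chain w in $X'^{[c]}\subseteq Z^{[c]}$. Then $z_0-g(w)$ is a finite cycle in the contractible complex Z, so φ vanishes on it. But ⟨φ,g(w)⟩ = 0 by the choice of b, whereas $\langle\varphi,z_0\rangle=\langle\varphi,z\rangle\neq0$. This contradiction proves d ≤ k + 1.

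The fundamental group of a closed aspherical d-manifold has cohomological dimension d, which gives the vertex bound. The upper bound for $T^d$ is the construction of [KL]. ∎

## 4. Proof of Theorem 3

### 4.1 Upper bounds

For the first claim of (a), apply Theorem 1 to $X=VR_t(P)$. Here Δ(X) ≤ n and $X^{[c]}\subseteq VR_{ct}(P)$.

For the second, let L ⊆ P be a maximal set with pairwise distances greater than t. Let ν: P → L be a nearest-point map; it moves points by at most t. Take X to be the graph induced complex of [DFW],
$$X=\{\nu(\sigma):\sigma\in VR_t(P)\}.$$
Each set σ ∪ ν(σ) has diameter at most 3t. So the composite $VR_t(P)\to X\to VR_{3t}(P)$ is contiguous to the inclusion, and $X^{[c]}\subseteq VR_{3ct}(P)$.

A ball of radius 3t is covered by at most $8^{\mathrm{ddim}}$ balls of radius 3t/8, each containing at most one point of L. Hence $\Delta(X)\le8^{\mathrm{ddim}}$, and Theorem 1 applies. ∎

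**An algorithmic consequence.** Taking ℓ = 1, every bar of degree above C log² n has death/birth ratio at most 2, for an absolute constant C. Deleting these bars changes the barcode by multiplicative bottleneck distance at most √2. Thus the standard persistence algorithm, run only through degree C log² n, computes a √2-approximation of the entire barcode in $n^{O(\log^2n)}$ field operations.

### 4.2 Long bars in superlogarithmic degree

Put s = 3r and η = 1/(2s), and let m ≥ 2. We cover a sphere of dimension $m^s-1$ by few sets, in such a way that no short chain of these sets joins antipodal points.

Index coordinates by words $i\in[m]^s$, and let $S=\{y\in\mathbb R^{[m]^s}:\|y\|_\infty=1\}$. For a word a of length at most s, put
$$\|y\|_a=\max\{|y_i|: i\text{ begins with }a\}.$$

A *label* consists of functions $\pi_j:[m]^{j-1}\to[m]$ for 1 ≤ j ≤ s, together with a function $z:J\to\eta\mathbb Z\cap[-1,1]$, where
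$$J=\{i\in[m]^s:\ i_j=\pi_j(i_1\cdots i_{j-1})\text{ for some }j\}.$$
Its *cell* is the closed set of y ∈ S satisfying both of the following:

- $\|y\|_{a\pi_j(a)}=\|y\|_a$ for all j and all $a\in[m]^{j-1}$, where $a\pi_j(a)$ denotes concatenation;
- $|y_i-z_i|\le\eta/2$ for all i ∈ J.

The cells cover S: given y, choose a maximizing letter after each word and round the coordinates in J. Since $|J|\le sm^{s-1}$, the number of labels is at most
$$m^{2m^{s-1}}(4s+1)^{sm^{s-1}}\le\exp(C_s\,m^{s-1}\log m). \tag{4}$$

If y and y′ lie in the same cell, then $|y_i-y_i'|\le\eta$ for i ∈ J. Also $\big|\|y\|_a-\|y'\|_a\big|\le\eta$ for every word a of length less than s. Indeed, both maxima are attained at the word obtained by extending a according to the $\pi_j$, and that word lies in J.

**Lemma 9.** Suppose $y^0,\dots,y^s\in S$, and $y^{j-1},y^j$ lie in a common cell for each j. Then $y^s\ne-y^0$.

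*Proof.* Let $a_0$ be the empty word. Put $a_j=a_{j-1}\pi_j(a_{j-1})$, where $\pi_j$ is taken from the label of the j-th cell. Then
$$\|y^j\|_{a_j}=\|y^j\|_{a_{j-1}}\ge\|y^{j-1}\|_{a_{j-1}}-\eta .$$
So the word $i=a_s$ satisfies $|y^s_i|\ge1-s\eta=1/2$.

By construction, i belongs to the set J of each of the s labels. Hence $|y_i^s-y_i^0|\le s\eta=1/2$. If $y^s=-y^0$, this difference would be at least 1. ∎

Let $\tilde P$ be the set of labels with nonempty cells. Join two labels when their cells intersect, and use the graph metric. The graph is connected because S is.

Negating z defines an isometric involution v ↦ −v of $\tilde P$, which negates cells. We claim that dist(v,−v) > s for every v. Otherwise there is a walk $v=v_0,\dots,v_s=-v$, with repetitions allowed. For j < s choose $y^j$ in the cells of both $v_j$ and $v_{j+1}$, and set $y^s=-y^0$. This contradicts Lemma 9.

Give $P=\tilde P/\pm$ the quotient metric. We claim that $VR_r(\tilde P)\to VR_r(P)$ is a double cover. Given a simplex of $VR_r(P)$, fix a lift v of one of its vertices. Each other vertex has a unique lift within distance r of v. Let u and u′ be two such lifts. If dist(u,−u′) ≤ r, then dist(u′,−u′) ≤ 3r = s, which is impossible. So dist(u,u′) ≤ r. Thus each simplex has exactly two lifts, and they are disjoint. Let $w\in H^1(VR_r(P);\mathbb F_2)$ classify this cover.

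Choose τ > 0 so that disjoint cells are more than 2τ apart. The weights max{0, τ − dist(y, cell of v)}, once normalized, define an odd map $S\to VR_1(\tilde P)$. It descends to
$$\mathbb{RP}^{m^s-1}\to VR_1(P)\to VR_r(P).$$
The composite pulls w back to the generator of $H^1(\mathbb{RP}^{m^s-1};\mathbb F_2)$. So $w^{m^s-1}$ is nonzero on the image of the fundamental class. Therefore $H_j(VR_1;\mathbb F_2)\to H_j(VR_r;\mathbb F_2)$ is nonzero for $j=m^s-1$.

Given a large n, take the largest m for which the right side of (4) is at most n, and add distant points to reach exactly n points. Then
$$j=\Omega_s\big((\log n/\log\log n)^{s/(s-1)}\big),$$
which exceeds $(\log n)^{1+1/s}$ for large n. This proves Theorem 3(b). ∎

## 5. Proof of Theorem 4

### 5.1 The lower bound

Apply Theorem 3(b) with r = ⌈c²⌉. If F is a c-approximation, the nonzero map in degree j factors through $H_j(F_c;\mathbb F_2)$. So $F_c$ contains a j-simplex, and hence at least $2^j$ simplices. This proves (b). ∎

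### 5.2 A witness complex whose witnesses are measures

Assume n ≥ 2. For a probability distribution x on P and a point u ∈ P, put
$$m_u(x)=\sum_v x(v)\,\mathrm{dist}(u,v).$$
Given weights $\xi_u\in[0,\varepsilon]$, put $f_u=e^{-\xi_u}m_u$. These are linear functions on the simplex of distributions. Define two filtrations:

- $N_t$ is the nerve of the sets $\{x:f_u(x)\le t\}$, for u ∈ P;
- $W_t$ is the nerve of the sets $\{x:f_u(x)\le t\text{ and }f_u(x)\le f_v(x)\text{ for all }v\}$, for u ∈ P.

Both families consist of compact convex sets, and both have union $\{\min_u f_u\le t\}$. By the functorial nerve theorem [BKRR], the inclusion $W_t\subseteq N_t$ is a homotopy equivalence for every t. Moreover,
$$VR_t(P)\subseteq N_t\subseteq VR_{2e^\varepsilon t}(P).$$
For the first inclusion, take x to be the point mass at a vertex of the simplex. The second follows from $\mathrm{dist}(u,u')\le m_u(x)+m_{u'}(x)$.

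So with $c=\sqrt{2e^\varepsilon}$, the filtration $t\mapsto W_{t/c}$ is a c-approximation. It remains to choose the weights so that $W_\infty=\bigcup_tW_t$ is small.

### 5.3 Random weights

Take the $\xi_u$ to be independent exponential variables of rate β = log(4n)/ε. With probability at least 3/4, all of them are at most ε. Call this event E.

Put η = 1/(4β). For nonempty B ⊆ P and $y\in\mathbb R^B$, define the set of near-maximizers
$$T(B,y)=\{u\in B:\ \xi_u-y_u\ge\max_{v\in B}(\xi_v-y_v)-\eta\}.$$

**Lemma 10.** For fixed (B,y), we have $\mathbb E\,2^{|T(B,y)|}\le4$.

*Proof.* Let 1 ≤ j < |B|. Condition on the set of j indices with the largest values of $\xi_u-y_u$, and on the values at all other indices. Let a be the largest of those other values.

By memorylessness, the top j values are then independent, and each equals $\max(a,-y_u)$ plus an exponential variable of rate β. If |T(B,y)| > j, all of them are at most a + η. This has probability at most $(\beta\eta)^j=4^{-j}$. Hence the expectation is at most $\sum_{j\ge0}2^{j+1}4^{-j}=4$. ∎

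**Lemma 11.** There is a family $\mathcal N$ of $n^{O(\varepsilon^{-2}\log^3n)}$ pairs (B,y), independent of the weights, with the following property. On the event E, every simplex of $W_\infty$ with at least two vertices is contained in T(B,y) for some $(B,y)\in\mathcal N$.

*Proof.* Put τ = η/32 and $s=\lceil2\tau^{-2}\log(4n)\rceil$. Consider all choices of

- a point $u_0\in P$ and a positive distance ρ from $u_0$ to another point of P;
- points $v_1,\dots,v_s\in P$;
- a number $\alpha\in\tau\mathbb Z\cap[0,3]$.

For each choice, let B be the closed ball of radius ρ about $u_0$. For u ∈ B put
$$g_u(v)=\frac{\mathrm{dist}(u,v)-\mathrm{dist}(u_0,v)}\rho\in[-1,1],\qquad z_u=1+\frac\alpha s\sum_{i=1}^sg_u(v_i).$$
If all $z_u$ are positive, put (B, log z) into $\mathcal N$. Then $|\mathcal N|\le n^{s+2}(3/\tau+1)$, which has the stated order.

Now assume E, and let $\sigma\in W_\infty$ have at least two vertices. There is a distribution x such that every u ∈ σ minimizes $f_u(x)$. Fix $u_0\in\sigma$ and put $m=m_{u_0}(x)$. Then m > 0, since otherwise x is the point mass at $u_0$ and the minimizer is unique.

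Since $e^\varepsilon\le2$, we have $m_u(x)\ge m/2$ for all u ∈ P, and $m_u(x)\le2m$ for u ∈ σ. Hence $\rho:=\max_{u\in\sigma}\mathrm{dist}(u,u_0)\le3m$. The corresponding ball B contains σ, and for u ∈ B,
$$m_u(x)/m=1+(\rho/m)\,\mathbb E_{v\sim x}\,g_u(v).$$

Sample $v_1,\dots,v_s$ independently from x. By Hoeffding's inequality, the empirical mean of a given $g_u$ errs by more than τ with probability at most $2e^{-s\tau^2/2}\le1/(2n)$. So some sample has error at most τ for all u ∈ B. Choose α within τ of ρ/m. Then
$$|z_u-m_u(x)/m|\le4\tau\le\tfrac14.$$
Both numbers are therefore at least 1/4, and their logarithms differ by at most 16τ = η/2.

Every u ∈ σ maximizes $\xi_u-\log(m_u(x)/m)$ over B. Hence σ ⊆ T(B, log z). ∎

By Lemma 10 and Markov's inequality, $\sum_{\mathcal N}2^{|T(B,y)|}\le16|\mathcal N|$ with probability at least 3/4. So with probability at least 1/2, the event E holds and $W_\infty$ has at most $n+16|\mathcal N|$ simplices. This proves Theorem 4(a). ∎

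The construction is effective. One linear program decides whether a given set belongs to $W_\infty$ and finds its birth time. Adding one vertex at a time generates the filtration with O(n) linear programs per simplex.

## 6. What remains open

The base of the exponential for the torus lies between $e^{1/24}$ and 2. For a large fixed ratio c of scales, the optimal exponent of log n in Theorem 3 lies between 1 + Ω(1/c) and 1 + O(1/log c). The exponents in the two parts of Theorem 4 also do not match. At c = √2 exactly, Section 4.1 gives a quasi-polynomial approximation of the barcode, but we do not obtain a homotopy approximation of that size.
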